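\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\CS}{\mathit{CS}}
\newcommand{\Spinc}{\(\mathrm{Spin}^c\) }
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\PD}{PD}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
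\numberwithin{equation}{section}

\title{Lattice Homotopy Computes Seiberg--Witten Floer Homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When the link of a normal complex surface singularity is a rational homology sphere, it carries two homotopy types: the filtered lattice space of its resolution graph, and Manolescu's Seiberg--Witten Floer spectrum. We prove that the first computes the second. For every negative definite plumbing tree and every \Spinc structure, the \(S^1\)-equivariant Floer spectrum is obtained by placing a representation sphere over each cube of the lattice space. This was previously known for almost rational graphs. Along the way, we realize the lattice space as the set of critical points of a perturbed Chern--Simons--Dirac functional, and its height function as spectral flow.
\end{abstract}
\maketitle
\tableofcontents

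\section{Introduction}

A space can have a Floer group as its homology and still have nothing to do with the equations that define that group. Invariance shows that such a space depends only on the underlying manifold, but it leaves open whether the cells are attached in the way that Floer theory would attach them. This paper settles that question for the lattice space.

Let \(G\) be a negative definite plumbing tree of spheres, \(X_G\) the plumbing, and \(\tf\) a \Spinc structure on \(Y_G=\partial X_G\). The lattice space is a cube decomposition of Euclidean space whose vertices are the characteristic classes \(K\) on \(X_G\) that represent \(\tf\). A vertex has weight \(w(K)=(K^2+|G|)/8\), and a cube has the least weight of its vertices. Thus \(2w\) is the height function \(h_U\) of \cite{NC1}. The \emph{lattice spectrum} is
\[\Hc(G,\tf)=\bigcup_{\square}\ \square_+\wedge S^{w(\square)\C},\]
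glued using the standard inclusions of the spheres \(S^{k\C}\). Section \ref{sub:lattice} makes this precise. On the other side is Manolescu's spectrum \(\SWF(Y_G,\tf)\) \cite{Man}.

\begin{theorem}\label{thm:main}
For every negative definite plumbing tree \(G\) and every \Spinc structure \(\tf\) on \(Y_G\), there is an \(S^1\)-equivariant stable homotopy equivalence
\[\SWF(Y_G,\tf)\simeq \Hc(G,\tf).\]
\end{theorem}

Let \(S_k\) be the union of the cubes of weight at least \(k\). After forgetting the circle action, the layers of this filtration are wedge summands of the Floer spectrum.

\begin{corollary}\label{cor:split}
Let \(k_*=\max w\), and read \(S/\emptyset\) as \(S_+\). Nonequivariantly,
\[\Sigma^{-k_*\C}\SWF(Y_G,\tf)\simeq\bigvee_{j\geq0}\Sigma^{-2j}\big(S_{k_*-j}/S_{k_*-j+1}\big).\]
\end{corollary}

The theorem also gives a gauge-theoretic meaning to knot lattice homotopy.

\begin{corollary}\label{cor:knot}
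Let \(G_{v_0}\) represent a generalized algebraic knot. Its doubly filtered knot lattice spaces, together with their flip maps, determine the \(S^1\)-equivariant Floer spectra of every surgery whose framing makes \(G_{v_0}\) a negative definite tree.
\end{corollary}

N\'emethi defined lattice homology and the spaces \(S_k\) \cite{Nem}, building on work of Ozsv\'ath and Szab\'o \cite{OS}. The version for knots is due to Ozsv\'ath, Stipsicz, and Szab\'o \cite{OSS}. Niemi-Colvin proved that the doubly filtered homotopy type is a natural invariant \cite{NC1} and that it satisfies a surgery formula \cite{NC2}. On the level of homology, Zemke identified the lattice and Heegaard Floer theories over \(\Z/2\) \cite{Zem}, and Borodzik, Liu, and Zemke did so for links \cite{BLZ}.

On the level of spaces, the closest earlier result is that of Dai, Sasahira, and Stoffregen \cite{DSS}. They introduced the lattice spectrum and proved Theorem \ref{thm:main} for almost rational graphs, where they also obtained a \(\mathrm{Pin}(2)\)-equivariant version. For those graphs the lattice space reduces to a path, and the spectrum is determined by its homology. For a general tree, cubes of every dimension can contribute.

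Our proof computes the Floer spectrum directly from the equations. It gives the equivalence up to a suspension by a rational multiple of \(\C\). Heegaard Floer homology enters only at the end, where the known value of the \(d\)-invariant shows that this suspension is trivial.

Section \ref{sec:back} reviews the two spectra and gives two conditions, regularity and simplicity, under which a family of Hermitian matrices produces the lattice spectrum. Section \ref{sec:dirac} builds a metric on \(Y_G\) with long cylinders and a family of Dirac operators over the lattice space. In Section \ref{sec:stretch} we stretch the cylinders, which leaves a system of ordinary differential equations on a metric tree, and we prove a vanishing result for that system. This gives regularity. The same result is used in Section \ref{sec:irred} to remove all irreducible monopoles by a holonomy perturbation. Section \ref{sec:simple} achieves simplicity, and Section \ref{sec:proof} assembles the proof.

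\subsection{Avenues for Future Work}
Our choices break conjugation symmetry, so we do not obtain the \(\mathrm{Pin}(2)\)-equivariant spectrum. The relation between the lattice involution and the Floer involution is therefore not settled here. We also do not compare our equivalence with Bauer--Furuta maps or with the naturality statement of \cite{NC1}. Finally, Corollary \ref{cor:split} turns the search for nontrivial Steenrod operations on these Floer spectra into a question about finite cube complexes.

\section{Lattice Spaces and Floer Spectra}\label{sec:back}

\subsection{The Lattice Spectrum}\label{sub:lattice}
Let \(\Vc\) be the vertex set of \(G\) and \(Q\) its intersection matrix. Choose a root, so that we can speak of parents, children, and depth. Fix a characteristic class \(K\) representing \(\tf\), and identify \(l\in\Z^{\Vc}\) with \(K-2\PD(l)\). For \(t\in\R^{\Vc}\), let \(w(t)\) be the weight of the smallest cube containing \(t\). Cubes are always closed. We have
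\begin{equation}\label{eq:slope}
w(l+v)-w(l)=-d_v(l+\tfrac12v),\qquad\text{where } d_v(t)=\tfrac12K(v)-(Qt)_v .
\end{equation}

The vector \(\zeta=-Q^{-1}(1,\dots,1)\) has positive entries. If \(v\) maximizes \(|t_v|/\zeta_v\), then
\begin{equation}\label{eq:outer}
\sign(t_v)(-Qt)_v\geq |t_v|/\zeta_v .
\end{equation}
Fix \(R>\max_v(|K(v)|+|Q_{vv}|+\deg v)\) such that every \(R_v=R\zeta_v\) is an integer, and put \(\Bc=\prod_v[-R_v,R_v]\). By \eqref{eq:slope} and \eqref{eq:outer}, any larger box of this form collapses onto \(\Bc\), one slab at a time, without decreasing \(w\). So \(\Bc\) carries the filtered homotopy type of the lattice space.

For \(C\subseteq\Bc\) and a function \(\nu\colon \Bc\to\Z_{>0}\), let
\[Z_\nu(C)=\{(t,x)\in C\times\C^\infty : x\in S(\C^{\nu(t)})\}.\]
Write \(\tilde\Sigma\) for unreduced suspension.

\begin{definition}
Choose \(\kk\in\Q\) so that \(w+\kk\) takes positive integer values on \(\Bc\). The \emph{lattice spectrum} is \(\Hc(G,\tf)=\Sigma^{-\kk\C}\tilde\Sigma Z_{w+\kk}(\Bc)\).
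\end{definition}

Since \(\Bc\) is contractible, this suspension is equivalent to the mapping cone of the projection to \(\Bc\). That cone is the union displayed in the introduction.

\subsection{Recognizing the Lattice Spectrum}
Let \(\square\subseteq\Bc\) be a cube spanned by the directions \(I\neq\emptyset\). Choose \(c\in I\) with no child in \(I\). At the midpoints of the edges of \(\square\) in direction \(c\), the function \(d_c\) takes one integer value or two consecutive ones. Hence there is a sign \(\epsilon\) with \(\epsilon d_c\geq0\) at all of these midpoints. We call \((c,\epsilon)\) a \emph{descending direction} of \(\square\).

\begin{definition}
Let \(A_t\), \(t\in\Bc\), be a smooth family of self-adjoint operators, and put \(\mu_v(\psi)=\ip{(\partial_vA_t)\psi,\psi}\).
\begin{enumerate}
\item The family is \emph{regular} if it is invertible at lattice points and has the following property. For every cube \(\square\), descending direction \((c,\epsilon)\), and \(t\in\square\), no nonzero \(\psi\in\ker A_t\) has \(\epsilon\mu_c\leq0\) and \(\mu_v=0\) for all \(v\in I-\{c\}\).
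\item The family is \emph{simple} if there is a continuous family of linear functionals \(y_t\) such that \(y_t\) is injective on \(\ker A_t\).
\end{enumerate}
\end{definition}

Applying regularity to the smallest cube containing \(t\) gives
\begin{equation}\label{eq:nonchar}
0\neq\psi\in\ker A_t\quad\Longrightarrow\quad \mu_v(\psi)\neq0\ \text{ for some \(v\) with } |t_v|<R_v .
\end{equation}

\begin{proposition}\label{prop:recognize}
Let \(A_t\) be a regular and simple family on a Hermitian space \(\mathbb E\) of finite dimension \(d\). Suppose \(A_l\) has \(w(l)+\kk\) negative eigenvalues at each lattice point \(l\). Put
\[Z_A(C)=\{(t,\psi)\in C\times S(\mathbb E):\ip{A_t\psi,\psi}<0\}.\]
Then \(\Sigma^{-\kk\C}\tilde\Sigma Z_A(\Bc)\simeq\Hc(G,\tf)\).
\end{proposition}

\begin{proof}
Let \(\lambda_1\leq\dots\leq\lambda_d\) be the eigenvalues of \(A_t\), and \(\nu(t)\) the number of negative ones. Put \(A'=A\oplus(-1)\) on \(\mathbb E\oplus\C^d\). Passing from \(A\) to \(A'\) suspends \(\tilde\Sigma Z_A(\Bc)\) by \(\C^d\). The normalized straight line from \(\psi\) to \(\max(-A'_t,0)\psi\) shows that \(Z_{A'}(C)\) is equivalent to its subspace of unit vectors in the negative spectral subspaces.

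We first use simplicity to choose bases of these subspaces. There is \(\delta>0\) such that at most one eigenvalue lies in \([-2\delta,2\delta]\), and \(y_t\) is nonzero on its eigenline. Let \(u_1,\dots,u_d\) be an orthonormal eigenbasis with \(y_t(u_k)>0\) whenever \(|\lambda_k|\leq2\delta\). Let \(e_k\) be the standard basis of \(\C^d\). Let \(\vartheta_k\) be a continuous function of \(\lambda_k\) that is \(0\) for \(\lambda_k\leq-\delta\) and \(\pi/2\) for \(\lambda_k\geq0\). The span \(\mathcal F_t\) of the vectors \(\cos\vartheta_k\,u_k+\sin\vartheta_k\,e_k\) does not depend on the eigenbasis. It is a vector bundle over \(\Bc\), and we trivialize it. The vector \(e_k'=-\sin\vartheta_k\,u_k+\cos\vartheta_k\,e_k\) is well defined and continuous on \(\{\lambda_k<0\}\). The negative subspace of \(A'_t\) is \(\mathcal F_t\oplus\ip{e'_1,\dots,e'_{\nu(t)}}\). We obtain a map \(Z_{\nu+d}(\Bc)\to Z_{A'}(\Bc)\) over \(\Bc\) that is an equivalence over every cube.

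Next we use regularity to compare \(\nu\) with \(w\). Fix a cube \(\square\) and a descending direction \((c,\epsilon)\). A zero eigenvalue is simple, so it is smooth with differential \((\mu_v)\). Apply regularity to the smallest face that contains both \(t\) and the direction \(c\). This gives a vector \(\xi\) tangent to that face, with \(\xi_c=-\epsilon\), along which the zero eigenvalue (if there is one) strictly decreases. A partition of unity turns these vectors into a vector field on \(\square\). It has \(\xi_c=-\epsilon\), it is tangent to the facets on which some other coordinate is constant, and \(\nu\) is nondecreasing along it.

Following the flow backward and inducting on the dimension of \(\square\) gives \(\nu\geq w+\kk\). So we may restrict our map to
\[Z_{w+\kk+d}(\Bc)\longrightarrow Z_{A'}(\Bc).\]
Following the flow forward retracts \(Z_{\nu+d}(\square)\) onto the part over one facet. By \eqref{eq:slope}, straight motion in the direction \(-\epsilon c\) retracts \(Z_{w+\kk+d}(\square)\) onto the part over the same facet. By induction the restricted map is an equivalence over every cube.

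On both sides, the inclusion of the part over \(\partial\square\) is a cofibration. It is a subcomplex on the left and the boundary of a manifold on the right. Gluing the cubes shows that the map is an equivalence. The circle acts freely, so it is an equivariant equivalence.
\end{proof}

\subsection{The Floer Spectrum}\label{sub:swf}
Let \(Y\) be a rational homology sphere with a metric and a \Spinc structure. Let \(V\) be the \(L^2_5\) completion of the space of pairs \((a,\psi)\), where \(a\) is a coclosed real one-form and \(\psi\) is a spinor. Let \(\mathsf D\) be the sum of \(*d\) and the Dirac operator with flat determinant.

Consider equivariant vector fields \(\mathsf D+c\), where \(c\colon V\to V\) is smooth and bounded on bounded sets. Project them to the spectral subspaces \(V^\lambda\) of \(\mathsf D\) for \((-\lambda,\lambda)\). By variation of constants, complete trajectories of the projections that are bounded in \(V\) are bounded in \(L^2_{5+1/2}\). They therefore subconverge in \(V\) to true trajectories as \(\lambda\to\infty\). So a closed bounded isolating neighborhood remains isolating in \(V^\lambda\) for large \(\lambda\). Its Conley index, desuspended by the negative part of \(V^\lambda\), is a spectrum that is invariant under continuation \cite{GIP,Man}.

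Suppose that \(f\) has a gradient of this form, and that \(\mathcal C\) is a compact isolated set of critical points on which \(f\) is constant. Then \(\mathcal C\) is an isolated invariant set. We write \(\mathcal I(f,\mathcal C)\) for its index.

By \cite[Proposition 6.1.6]{LM}, \(\SWF\) can be computed after any very tame perturbation of the Chern--Simons--Dirac functional. Up to suspension by a rational multiple of \(\C\), it is the index of the set of all bounded trajectories. We use only two kinds of perturbation. One is a smooth function, with bounded gradient, of finitely many integrals \(\int a\wedge\omega\) with \(\omega\) closed. The other is \(\int\varsigma|\psi|^2\) for a smooth function \(\varsigma\). The gradient of the first is bounded and takes values in a fixed finite-dimensional space of smooth forms, and the gradient of the second is a smooth bundle map. Both are very tame.

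The flow in \cite{Man,LM} is the gradient flow for a modified metric on \(V\). Interpolating linearly to the \(L^2\) gradient preserves the zeros and keeps \(f\) strictly decreasing on other trajectories. This gives the form of the result that we need.

\begin{theorem}[\cite{Man,LM}]\label{thm:swf}
Let \(f\) be such a perturbation of the Chern--Simons--Dirac functional. If \(f\) is constant on its entire critical set \(\mathcal C\subset V\), then \(\SWF(Y,\tf)\simeq\Sigma^{x\C}\mathcal I(f,\mathcal C)\) for some \(x\in\Q\).
\end{theorem}

\section{Dirac Operators over the Lattice Space}\label{sec:dirac}

From now on \(Y=Y_G\). All integrals over three-manifolds and over two-tori are divided by \(4\pi^2\).

\subsection{The Metric}
Fix an integer \(k_0>\max_v\max_{\Bc}|d_v|\). For each vertex \(v\), take a copy of \(\mathbb{CP}^1\) with coordinate \(z\), and mark distinct points \(p_e\in\R\cup\{\infty\}\). There is one point for each edge at \(v\). There are also \(2k_0\) further points, called \emph{legs}, of which \(k_0\) have sign \(\epsilon_e=+1\) and \(k_0\) have sign \(\epsilon_e=-1\). The point \(\infty\) is called the \emph{top}. It is the edge to the parent, or one of the legs if \(v\) is the root.

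Give the punctured sphere a conformal metric with cylindrical ends \(dr^2+dy^2\), where \(r\geq-1\) and \(y\in\R/2\pi\Z\). We require that
\begin{equation}\label{eq:ends}
z-p_e=c_e\,e^{-r-iy}\ \text{ at a finite point},\qquad z=c_e\,e^{r+iy}\ \text{ at the top},
\end{equation}
with \(c_e>0\). Take the circle bundle of Euler number \(Q_{vv}\) with a connection form \(\eta_v\) that is flat near the marked points. On each end write \(\eta_v=dx\). With fibers of length \(2\pi\), the bundle over the punctured sphere is a manifold \(\hat M_v\) with flat cylindrical ends. The compact part obtained by removing \(r>0\) is the \emph{core} of \(v\).

Let \(N\) be a large number, to be fixed in Proposition \ref{prop:tree}, and put
\[N_v=N^{2^{\mathrm{depth}(v)}},\qquad \ell_v=N_v^{-3},\qquad \ell'_v=N_v^{-4}.\]
For a child \(c\) of \(v\) we then have
\begin{equation}\label{eq:scales}
N_c=N_v^2,\qquad N_c\ell_c=\ell'_v=\ell_v/N_v .
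\end{equation}
Let \(L\) be a further parameter, which will tend to infinity. Join the core of \(v\) to that of its parent by a flat \emph{neck} of length \(L\ell_v\), using \((x,r,y)\mapsto(-y,L\ell_v-r,-x)\). Extend each leg of \(v\) to length \(L\ell'_v\) and close it with a \emph{cap}, the product of the fiber with a fixed disk of nonnegative curvature. The result is \(Y\).

Let \(M_v\) be the core of \(v\) together with its necks, legs, and caps. It is a circle bundle over a sphere \(\Sigma_v\) with \(\deg v\) holes. Let \(M'_v\subset M_v\) be the part cut off at the middles of the necks.

\subsection{The Connections}
Define a one-form \(\theta_v\) on \(Y\) as follows. On \(M_v\) it is \(\eta_v\). For a neighbor \(u\), on \(M_u\) it is pulled back from a form on the base that equals \(-dy\) on the end toward \(v\) and vanishes on all other ends and caps. Elsewhere it is zero. Call a two-form \emph{horizontal} if on each \(M_u\) it is pulled back from \(\Sigma_u\). Then \(d\theta_v\) is horizontal and supported in the cores, and
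\[\frac1{2\pi}\int_{\Sigma_u}d\theta_v=-Q_{uv}=\int_Y\theta_u\wedge d\theta_v .\]
Write \(\theta_t=\sum t_v\theta_v\) and \(\CS(a)=\frac12\int a\wedge da\). The quadratic form \(q(t)=\CS(\theta_t)=-\frac12\ip{t,Qt}\) is positive definite.

Let \(\varpi_e\) be the Gauss curvature form of the cap on the leg \(e\). On the line bundle over \(X_G\) with Chern class \(K\), choose a connection whose Chern form is pulled back from the base spheres. We take this form to be \(\epsilon_e\varpi_e/2\pi\) on the caps, zero on the cylinders, and independent of \(N\) and \(L\) on the cores. It induces a \Spinc connection \(\nabla^0\) for \(\tf\). To a real one-form \(a\) we associate \(\nabla^0-ia\).

Over \(M_v\), a spinor is a section \(\psi=(\alpha,\beta)\) of \(E\oplus(E\otimes T\Sigma_v)\) for a line bundle \(E\). After adding a real function supported in the cores, the Dirac operator becomes \cite{MOY,AB}
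\[D_a=\begin{pmatrix}T&\Dc^*\\ \Dc&-T\end{pmatrix},\qquad T=i\nabla_1,\qquad \Dc=\nabla_2+i\nabla_3 .\]
Here direction \(1\) is the fiber, directions \(2\) and \(3\) are horizontal, and \(T\Sigma_v\) has the pulled back connection. We abbreviate \(D_{\theta_t}\) to \(D_t\).

The derivative of \(\ip{D_a\psi,\psi}\) with respect to \(a\) is the one-form \(J\) with components
\[J_1=|\alpha|^2-|\beta|^2,\qquad J_2=2\im\alpha\bar\beta,\qquad J_3=2\re\alpha\bar\beta .\]
Thus \(\mu_v=\int\theta_v\wedge*J\) for the family \(D_t\). We also write \(n=|\psi|^2\). The \emph{flux} through a torus in a cylinder is \(\Phi=\im\int_{T^2}\alpha\bar\beta\). It is conserved wherever \(D_a\psi=0\), since \(d^*J=0\) there.

On a cylinder, expand \(\psi\) in joint eigenvectors of \(i\nabla_x\) and \(i\nabla_y\), with eigenvalues \(m\) and \(h\). We use orthonormal bases that are independent of \(t\) and \(r\) and are permuted by \(e^{-iy}\), which raises \(h\) by one. In each mode the equation \(D_t\psi=0\) reads
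\begin{equation}\label{eq:mode}
\alpha'=-h\alpha+m\beta,\qquad \beta'=h\beta+m\alpha .
\end{equation}
A fiber bounds a disk in \(X_G\) on which the determinant is flat, so \(E\) has holonomy \(-1\) along it when \(t=0\). Hence \(m\in t_v+\frac12+\Z\). Likewise \(h\in-t_u+\frac12+\Z\) on the neck toward \(u\), while \(h\in\Z\) on a leg. We say that \(v\) is \emph{on a wall} if \(t_v\in\frac12+\Z\). Viewing a neck from its other vertex replaces
\begin{equation}\label{eq:swap}
(m,h,J_1,J_2,J_3)\quad\text{by}\quad(-h,-m,-J_3,-J_2,-J_1).
\end{equation}

If \(v\) is on a wall, the sections with \(T\alpha=0\) form a line bundle over \(\Sigma_v\), and so do the sections \(\bar\beta\) with \(T\beta=0\). Their Chern forms have integrals
\begin{equation}\label{eq:degree}
d_v(t)-1+\tfrac12\deg v\quad\text{and}\quad -d_v(t)-1+\tfrac12\deg v
\end{equation}
respectively. Each negative cap contributes \(-1\) to the first and \(0\) to the second, and each positive cap does the reverse.

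We will use the argument principle in the following form. The number of zeros of a holomorphic section \(\alpha\) is the integral of the Chern form, plus the limiting slopes of the circle averages of \(\log|\alpha|\) on the ends.

\subsection{States}
\begin{definition}
A \emph{state} at \(v\) is a bounded solution of \(D_t\psi=0\) on \(\hat M_v\). An end is \emph{critical} if it has a mode with \(m=h=0\). The \emph{boundary value} \((\alpha_e,\beta_e)\) is the coefficient of that mode at \(r=0\), and it is zero if \(e\) is not critical. We put \(\|\alpha\|^2=\sum_e|\alpha_e|^2\), and similarly for \(\beta\).
\end{definition}

\begin{lemma}\label{lem:states}
Let \(t\in\Bc\). There are no nonzero states unless \(v\) is on a wall. There is a constant \(C\), independent of \(t\), \(N\), and \(L\), such that every state has the following properties.
\begin{enumerate}
\item[(a)] \(\sum_e\alpha_e\bar\beta_e=0\).
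\item[(b)] \(\sup|\alpha|\leq C\sum_{\mathrm{legs}}|\alpha_e|\), and similarly for \(\beta\).
\item[(c)] \(\|\alpha\|\,\|\beta\|\leq C\sum_e|\alpha_e\beta_e|\).
\item[(d)] If \((v,+)\) is a descending direction of a cube containing \(t\), then \(\|\beta\|\leq C\sum_{\mathrm{positive\ legs}}|\beta_e|\). For \((v,-)\) the same holds with \(\alpha\) and the negative legs.
\item[(e)] If the boundary values of \(J_3\) are all nonnegative or all nonpositive, and \(|J_3|=n\) on the legs, then the state is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator \(T\) commutes with \(D_t\). On its \(m\)-eigenspace, \(\alpha\bar\beta\) is a \((1,0)\)-form on the base, and the Dirac equation gives
\begin{equation}\label{eq:dbar}
d(\alpha\bar\beta)=i\,m|\psi|^2\,\mathrm{vol}.
\end{equation}
If \(m\neq0\), a bounded solution decays exponentially, so it vanishes by Stokes' theorem. If \(m=0\), then \(\alpha\) and \(\bar\beta\) are holomorphic. Their product is a meromorphic form on \(\mathbb{CP}^1\) with at most simple poles, and its residues are \(-\alpha_e\bar\beta_e\). This proves (a). If all the residues vanish then so does the form, and hence \(\alpha=0\) or \(\beta=0\).

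Form \(t^-\) and \(t^+\) from \(t\) by rounding the coordinates of the neighbors of \(v\) to nearest integers, with ties rounded down and up respectively. By \eqref{eq:mode}, \eqref{eq:degree}, and the argument principle, the bounded holomorphic \(\alpha\) and \(\bar\beta\) are the sections of
\[\mathcal O(d_v(t^-)-1+k_0)\quad\text{and}\quad\mathcal O(-d_v(t^+)-1+k_0).\]
The boundary value on a leg is the value of the section at \(p_e\). Both degrees are less than \(2k_0\), and in the situation of (d) the relevant degree is less than \(k_0\). So in each of (b), (c), and (d), the left side vanishes when the right side does.

To obtain uniform constants, note that \((\alpha,0)\) and \((0,\beta)\) are themselves states. A state attains its maximum on the core, because \(|\psi|^2\) is bounded and subharmonic on the ends. So the pairs \((t,\psi)\) with \(\sup|\psi|=1\) are compact under local convergence. The values on the legs and the products \(\alpha_e\bar\beta_e=\int_{T^2}\alpha\bar\beta\) are continuous on this set, and the inequalities follow.

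In (e), part (a) forces every \(J_3\) to vanish. So \(n=0\) on the legs, and (b) applies.
\end{proof}

Part (b) is the purpose of the legs. It ensures that no solution is concentrated on a core, where it would be lost in the limit \(L\to\infty\).

\section{Stretching to a Metric Tree}\label{sec:stretch}

\subsection{Limits}
We treat harmonic spinors and small monopoles together. In statements about sequences we omit the index and pass to subsequences freely.

\begin{definition}
A \emph{stretching sequence} consists of \(L\to\infty\), parameters \(t\) converging to a point of \(\Bc\), scales \(\Lambda\to\infty\) with either \(\Lambda=L\) or \(\Lambda/L\to0\), one-forms \(b\), and spinors \(\psi\) with \(\sup|\psi|=1\). We require that \(D_{\theta_t+b}\psi\) be uniformly bounded and supported in the cores, and that
\[*db=-\kappa\Lambda^{-2}J,\qquad \int_Y|db|=O(1/\Lambda),\]
where \(\kappa\geq0\) converges.
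\end{definition}

On a cylinder, Cartan's homotopy formula shows that \(b\) differs from its \(T^2\)-average by an exact form and a term of size \(O(\Lambda^{-2})\). After a gauge transformation, \(\psi\) therefore satisfies \eqref{eq:mode} up to \(O(\Lambda^{-2})\), where \(m\) and \(h\) are now functions of \(r\). Their derivatives are the torus averages of \(\kappa\Lambda^{-2}J_3\) and \(-\kappa\Lambda^{-2}J_1\).

The \emph{low mode} of an end is the one minimizing \(m^2+h^2\) at \(r=0\). For this mode, call the end \emph{open} if \(\Lambda m(0)\) and \(\Lambda h(0)\) converge, and \emph{closed} if one of them diverges. Call \(v\) \emph{live} if \(\Lambda m(0)\) converges. The fiber holonomies at the different ends of \(v\) agree up to \(O(\Lambda^{-2})\), so this does not depend on the end. On a leg, Stokes' theorem gives \(h=O(1/\Lambda)\). So a leg is open exactly when its vertex is live. When \(\Lambda=L\), a neck is open exactly when both of its vertices are live.

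\begin{lemma}\label{lem:limit}
A stretching sequence has the following properties.
\begin{enumerate}
\item After gauge transformations, \(\psi\) converges on compact subsets of each \(\hat M_v\) to a bounded spinor \(\psi_v\). These limits are not all zero.
\item On an open end, regard the low mode, \(\Lambda m\), and \(\Lambda h\) as functions of \(r/\Lambda\). On bounded intervals they converge to a solution of
\begin{equation}\label{eq:ode}
\alpha'=-h\alpha+m\beta,\quad \beta'=h\beta+m\alpha,\quad m'=\kappa J_3,\quad h'=-\kappa J_1 .
\end{equation}
Its initial value is the boundary value of \(\psi_v\), up to phase. The other modes tend to zero away from the endpoints.
\item On a closed end, all of \(\psi\) tends to zero away from the endpoints on this scale. The boundary value of \(\psi_v\) has \(J_2=0\) and \(J_3=-n\lim m/\sqrt{m^2+h^2}\). In particular \(\alpha_e\beta_e=0\) if \(v\) is live.
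\item If \(D_{\theta_t+b}\psi\to0\), then each \(\psi_v\) is a state, and \(\psi_v=0\) unless \(v\) is live.
\end{enumerate}
\end{lemma}

\begin{proof}
A multiple of any loop in a core bounds a chain that is a product along the cylinders. Hence the periods of \(b\) tend to zero, and \(b\to0\) on compact sets in suitable gauges. Elliptic estimates give the convergence in (1). By the Weitzenb\"ock formula, \(|\psi|^2\) is subharmonic off the cores. This includes the caps, where the scalar curvature dominates the curvature of the determinant. So the maximum is attained on a core, which proves (1).

On an interval of length \(r_1=O(\Lambda)\) we have \(\psi'=B\psi+O(1/\Lambda)\) in \(L^2(T^2)\). Here \(B\) is the operator in \eqref{eq:mode} at \(r=0\), with eigenvalues \(\pm\sqrt{m^2+h^2}\). Let \(\psi_+\) and \(\psi_-\) be the parts of \(\psi\) with eigenvalues at least \(\lambda>0\) and at most \(-\lambda\). Variation of constants gives
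\[\|\psi_+(r)\|\leq Ce^{-\lambda(r_1-r)}+\frac C{\lambda\Lambda},\qquad \|\psi_-(r)\|\leq Ce^{-\lambda r}+\frac C{\lambda\Lambda}.\]
With \(\lambda\Lambda\to\infty\), this covers every mode except the low mode of an open end. For that mode, the Arzel\`a--Ascoli theorem gives (2). On a closed end, \(\psi_+(0)\to0\). So the boundary value lies in the limit of the negative eigenlines of the low mode, which is (3).

For (4), suppose that \(v\) is not live but is on a wall in the limit. Then \(m\) has the same sign at all ends, and \(h/m\to0\) on the legs. Now (3) and Lemma \ref{lem:states}(e) give \(\psi_v=0\).
\end{proof}

\begin{definition}
A \emph{tree solution} on a subtree \(I\subseteq G\) consists of a state at each \(v\in I\), a solution of \eqref{eq:ode} on \([0,\ell'_v]\) for each leg of \(v\), and a solution on \([0,\ell_v]\) whenever the parent of \(v\) lies in \(I\). The last is viewed from the parent by means of \eqref{eq:swap}. We require the following.
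\begin{enumerate}
\item The initial values at \(v\) are the boundary values of its state up to phase, and they share one value \(m(0)=m_v\).
\item At an end leading out of \(I\) we have \(\alpha_e\beta_e=0\).
\item At the far end of a leg we have \(h=0\). There \(\beta=0\) if the leg is positive and \(\alpha=0\) if it is negative.
\end{enumerate}
Let \(\bar\mu_v\) be the sum of \(\int J_1\,dr\) over the intervals at \(v\), all viewed from \(v\).
\end{definition}

Suppose that \(\Lambda=L\) and \(D_{\theta_t+b}\psi\to0\). Then Lemma \ref{lem:limit} gives a nonzero tree solution on some component \(I\) of the live vertices, and
\begin{equation}\label{eq:mulimit}
\mu_v(\psi)/L\longrightarrow\bar\mu_v\qquad(v\in I).
\end{equation}
To check the third condition, note that \(h=O(\Lambda^{-2})\) at a cap. Moreover, the limit of \(\bar\beta\) near a positive cap is a bounded holomorphic section of a bundle whose Chern form has integral \(-1\). It vanishes by the argument principle. The same holds for \(\alpha\) near a negative cap.

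\subsection{Vanishing on the Tree}
Along a solution of \eqref{eq:ode},
\[J_1'=-2hn,\qquad J_2'=0,\qquad J_3'=2mn,\qquad n'=2(mJ_3-hJ_1).\]
Both \(mJ_3\) and \(-hJ_1\) are nondecreasing. Therefore \(n\) is convex, and \(|J_1|\) first decreases and then increases. Put \(F_\ell(x)=\min(\ell x,\sqrt{x/\kappa})\), read as \(\ell x\) when \(\kappa=0\), and put \(x^-=\max(-x,0)\).

\begin{lemma}\label{lem:ode}
Consider a solution of \eqref{eq:ode} on \([0,\ell]\).
\begin{enumerate}
\item[(a)] \(\int J_1\geq-F_\ell(J_1(0)^-)-F_\ell(J_1(\ell)^-)\).
\item[(b)] For each \(r_0\) we have \(J_3(0)=\vartheta J_3(r_0)-2m(0)g\), with \(0\leq\vartheta\leq1\) and \(0\leq g\leq\int_0^{r_0}n\).
\item[(c)] On a leg of a tree solution, \(n\) and \(|J_1|\) are nonincreasing and \(\epsilon_eJ_1\geq0\). If \(n(0)>0\), then \(\int|J_1|\geq\frac12|J_1(0)|\min\big(\ell,(\kappa n(0))^{-1/2}\big)\).
\end{enumerate}
\end{lemma}

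\begin{proof}
Take a subinterval on which \(J_1<0\) and \(|J_1|\) is monotone, with maximum \(x\). There \(h\) has constant sign and \(|(h^2)'|\leq2\kappa|h|n=\kappa|J_1'|\). So \(\kappa\int|J_1|\), which is the change in \(h\), is at most \(\sqrt{\kappa x}\). The set \(\{J_1<0\}\) is covered by at most two such subintervals, with their maxima at \(0\) and \(\ell\). This proves (a).

For (b), solve \(u''=2\kappa nu\) with \(u(0)=1\) and \(u'(r_0)=0\). Then \(0<u\leq1\) on \([0,r_0]\). The function \(m\) solves the same equation, and constancy of the Wronskian gives the formula with \(\vartheta=u(r_0)\) and \(g=\int_0^{r_0}nu\). When \(\kappa=0\), integrate \(J_3'\) directly.

In (c), both \(hJ_1\) and \(n'\) vanish at \(\ell\), which gives the first assertions. With \(A=\int|J_1|\) we have \(|h|\leq\kappa A\). Hence \(|J_1(r)|\geq|J_1(0)|-2\kappa An(0)r\). Integrating the positive part of this bound gives the last assertion.
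\end{proof}

\begin{proposition}\label{prop:tree}
If \(N\) is large, the following holds for all \(t\in\Bc\) and \(\kappa\geq0\). Suppose that at every vertex \(v\) of a tree solution, either \(\bar\mu_v=0\), or \(\epsilon\bar\mu_v\leq0\) for a descending direction \((v,\epsilon)\) of a cube containing \(t\). Then the spinors in the tree solution are zero.
\end{proposition}

\begin{proof}
Constants in this proof are independent of \(N\), \(t\), and \(\kappa\). The flux vanishes on the legs and at the ends leading out of \(I\). Since \(I\) is a tree, Lemma \ref{lem:states}(a) shows that \(J_2=0\) everywhere.

Put \(n_v=\|\alpha\|^2+\|\beta\|^2\). If the parent of \(v\) lies in \(I\), call the interval leading to it the \emph{upper interval}, and let \(\bar n_v\) be the value of \(n\) at its far end. Otherwise put \(\bar n_v=0\). We prove the following by induction from the leaves of \(I\). The last two statements concern the upper interval, if there is one.
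\begin{enumerate}
\item[(i)] \(n_v\leq CN_v\bar n_v\).
\item[(ii)] \(|J_1|\leq C\bar n_v/N_v\) at some point.
\item[(iii)] \(J_3(0)\) lies within \(C\bar n_v/N_v\) of the segment from \(0\) to \(J_3(\ell_v)\).
\end{enumerate}
This suffices. Statement (i) gives \(n_v=0\) at the highest vertex of \(I\), and \(\bar n_c\leq n_v\) for each child \(c\) of a vertex \(v\).

Assume the statements for the children of \(v\), and put \(\eta=N_v^{-2}\). Exchanging \(\alpha\) with \(\beta\) and \(h\) with \(-h\) preserves \eqref{eq:ode}. So we may assume that
\[\bar\mu_v\leq0\qquad\text{and}\qquad\|\beta\|\leq C\|\alpha\|.\]
When \(\bar\mu_v=0\) this is just a choice. In the other case it follows from Lemma \ref{lem:states}(d), because \(|\beta_e|\leq|\alpha_e|\) on positive legs.

\emph{Step 1: \(\beta\) is small.} At each end \(e\) that does not lead to the parent, we claim that
\[J_3(0)=-2m_vg_e+O(\eta n_v),\qquad0\leq g_e\leq C\ell'_vn_v .\]
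At an end leading out of \(I\), take \(g_e=0\). On a leg, use Lemma \ref{lem:ode}(b) with \(r_0=\ell'_v\). On the interval to a child \(c\), use it at the point supplied by (ii), recalling \eqref{eq:swap}. There convexity, (i), and \eqref{eq:scales} give \(\int n\leq CN_c\ell_cn_v=C\ell'_vn_v\).

Put \(g=\sum g_e\). By Lemma \ref{lem:states}(a), the end toward the parent has \(J_3(0)=2m_vg+O(\eta n_v)\). This value is zero if there is no upper interval. Lemma \ref{lem:states}(c) now gives
\begin{equation}\label{eq:product}
\|\alpha\|\,\|\beta\|\leq C(|m_v|g+\eta n_v).
\end{equation}
There are two cases. In the first, \(|m_v|g\leq C\eta n_v\). In the second, the upper interval exists, and on it \(J_3(0)\) has the sign of \(m_v\) and size at least \(|m_v|g\). Then \(|m|\) and \(|J_3|\) increase along that interval, and \(|J_3|'\geq2|m||J_3|\geq2m_v^2g\). Hence \(\bar n_v\geq2\ell_vm_v^2g\), and so \(m_v^2g^2\leq Cn_v\bar n_v/N_v\). In both cases \eqref{eq:product} yields
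\begin{equation}\label{eq:beta}
\|\beta\|^2\leq C(\bar n_v/N_v+\eta^2n_v).
\end{equation}

\emph{Step 2: proof of (i).} Write \(F=F_{\ell'_v}\). Every interval at \(v\) starts with \(J_1\geq-\|\beta\|^2\). A leg ends with the same bound. By (iii) and \eqref{eq:swap}, the interval to a child ends with \(J_1\geq-\|\beta\|^2-C\eta n_v\). By Lemma \ref{lem:ode}(a), each of these intervals contributes at least
\begin{equation}\label{eq:lower}
-CF(\|\beta\|^2+\eta n_v)
\end{equation}
to \(\bar\mu_v\). The upper interval contributes at least \(-F(N_v\|\beta\|^2)-F(N_v\bar n_v)\).

Suppose that \(n_v>0\) and \(N_v\bar n_v\leq\delta n_v\), where \(\delta\) is small. Then \(\|\beta\|^2/n_v\) is small by \eqref{eq:beta}. On negative legs \(|\alpha_e|\leq|\beta_e|\). So by Lemma \ref{lem:states}(b), some positive leg has \(J_1(0)\geq n_v/C\). By Lemma \ref{lem:ode}(c) it contributes at least \(F(n_v)/C\). Since \(F(\lambda x)\leq\sqrt\lambda F(x)\) for \(\lambda\leq1\), we find
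\[\bar\mu_v\geq F(n_v)\big(1/C-C\sqrt{\delta+\eta}\big).\]
This is positive for a fixed small \(\delta\) and all large \(N\). That contradiction proves (i).

\emph{Step 3: proof of (ii) and (iii).} By (i) and \eqref{eq:beta}, both \(\eta n_v\) and \(\|\beta\|^2\) are at most \(C\bar n_v/N_v\). In the first case of Step 1 this gives \(|J_3(0)|\leq C\bar n_v/N_v\). In the second case \(J_3(0)\) lies between \(0\) and \(J_3(\ell_v)\). This proves (iii).

Finally, \(\bar\mu_v\leq0\) and \eqref{eq:lower} show that the mean of \(J_1\) over the upper interval is at most \(C\bar n_v/N_v\). Its initial value is at least \(-C\bar n_v/N_v\). The intermediate value theorem gives (ii).
\end{proof}

We fix such an \(N\) for the rest of the paper.

\subsection{Regularity and Spectral Flow}
A \emph{core perturbation} is a smooth family \(P_t\), \(t\in\Bc\), of self-adjoint operators that are supported in the cores and independent of \(L\). We require each \(P_t\) to be the sum of a bundle map and a smoothing operator of finite rank.

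\begin{proposition}\label{prop:regular}
There is \(\delta_0>0\) with the following property. If a core perturbation has \(C^0\) operator norm at most \(\delta_0\), then for all large \(L\) the families \(D_t+sP_t\), \(s\in[0,1]\), are regular. Their spectral flow from \(l\) to \(l+v\) is \(w(l)-w(l+v)\).
\end{proposition}

\begin{proof}
If the first statement fails, there are counterexamples with \(\|P\|\to0\), in which \(L\) is as large as we like compared with the \(t\)-derivatives of \(P\). These form a stretching sequence with \(b=0\) and \(\Lambda=L\). We may assume that the cube and the descending direction are fixed. Live vertices are on walls in the limit, so they are among the directions of the cube. In particular the cube is not a lattice point. By \eqref{eq:mulimit}, the limit contradicts Proposition \ref{prop:tree}.

The operators stay invertible at lattice points, so it suffices to find the spectral flow for \(s=0\). Along the edge from \(l\) to \(l+v\), we have \(D_t^2\geq T^2\geq\frac14\) on each \(M_u\) with \(u\neq v\). At the endpoints the same bound holds on \(M_v\). A partition of unity on the necks shows that we can lengthen the necks further while keeping the endpoints invertible.

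The tangential operators on the necks are invertible along the edge. So the spectral flow is the sum of the spectral flows on the pieces \(M_u\) with infinite necks \cite{CLM}. Only \(M_v\) contributes, and only at the midpoint of the edge. There the holomorphic sections \(\alpha\) cross zero upward and the holomorphic sections \(\bar\beta\) cross downward. By \eqref{eq:degree}, these are the sections of \(\mathcal O(d_v-1)\) and \(\mathcal O(-d_v-1)\). The spectral flow is therefore \(d_v(l+\frac12v)\), and we conclude by \eqref{eq:slope}.
\end{proof}

\section{Removing the Irreducible Monopoles}\label{sec:irred}

Every real one-form can be written uniquely as \(a=\theta_t+b\) with \(\int b\wedge d\theta_v=0\) for all \(v\). Then \(\CS(a)=q(t)+\CS(b)\). We will replace \(q\) by a function that vanishes on \(\Bc\).

Let \(\phi_0(t)=\sum_v\phi_v(t_v)\). Here each \(\phi_v\) is smooth and convex, vanishes exactly on \([-R_v,R_v]\), and is linear near \(\pm\infty\). Let \(\phi\) be a smoothed maximum of \(\phi_0\) and \(q-C_0\), with \(C_0\) large. Then \(\phi=\phi_0\) near \(\Bc\), the difference \(\phi-q\) is constant outside a compact set, and \(\nabla\phi\) is a convex combination of \(\nabla\phi_0\) and \(\nabla q\). By \eqref{eq:outer},
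\begin{equation}\label{eq:phi}
t_v\,\partial_v\phi(t)>0\quad\text{if \(t\notin\Bc\) and \(v\) maximizes } |t_v|/\zeta_v .
\end{equation}

We also want the legs to stop being critical outside \(\Bc\). For a leg \(e\), let \(\tau_e=\int a\wedge\varpi_e\). This is an average over the cap of the fiber component of \(a\). Choose smooth functions \(\sigma_v\) with \(0\leq\sigma_v'\leq\frac12\), such that \(\sigma_v(x)=0\) for \(|x|\leq R_v+\frac18\) and \(\sigma_v'(x)=\frac12\) for \(|x|\geq R_v+\frac14\). Put
\[f(a,\psi)=\phi(t)+\CS(b)+\tfrac12\ip{D_a\psi,\psi}+\sum_v\sum_{\text{legs }e\text{ of }v}\epsilon_e\sigma_v(\tau_e).\]
This differs from the Chern--Simons--Dirac functional by perturbations of the two kinds in Section \ref{sub:swf}.

\begin{proposition}\label{prop:noirred}
For large \(L\), the critical points of \(f\) are, up to gauge, exactly the pairs \((\theta_t,0)\) with \(t\in\Bc\).
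\end{proposition}

\begin{proof}
Put \(t'=t+Q^{-1}\nabla\phi=Q^{-1}\nabla(\phi-q)\), which is bounded. A critical point satisfies
\begin{gather}
D_a\psi=0,\qquad da+\tfrac12*J=d\theta_{t'}-\sum\epsilon_e\sigma_v'(\tau_e)\varpi_e,\label{eq:crit1}\\
\partial_v\phi+\tfrac12\mu_v+\sum_{\text{legs }e\text{ of }v}\epsilon_e\sigma'_v(\tau_e)=0.\label{eq:crit2}
\end{gather}
Suppose first that \(\psi=0\). Then \(da\) is horizontal, so the average of \(a\) along a fiber is constant on each \(M_v\). By the definition of \(t\), this constant is \(t_v\). The sum in \eqref{eq:crit2} cancels, so \(t\in\Bc\) by \eqref{eq:phi}, and then \(db=0\). Conversely, these pairs are critical.

Now suppose that there are critical points with \(\psi\neq0\) for a sequence \(L\to\infty\).

\emph{Step 1: estimates.} The Weitzenb\"ock formula gives \(d^*d|\psi|^2+|\psi|^4\leq C|\psi|^2\), and we may take \(C=0\) off the cores. On the caps this uses \(0\leq\sigma_v'\leq\frac12\). So \(|\psi|\) is bounded. On a neck of length \(r_1\), compare \(|\psi|^2\) with the supersolution \(C(r^{-2}+(r_1-r)^{-2})\). On a leg of length \(r_1/2\), use the same function, extended by a constant over the cap. This gives the Keller--Osserman bound
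\begin{equation}\label{eq:KO}
|\psi|\leq C/(1+r),
\end{equation}
where \(r\) is the distance to the cores. Hence \(\mu\) is bounded. By \eqref{eq:crit2} so is \(t\), and we may assume that \(t\) converges.

The right side of the curvature equation in \eqref{eq:crit1} is horizontal. So on \(M_v\) we have \([\Dc,T]\alpha=|\alpha|^2\beta\). Let \(\chi\) be a cutoff function on \(\Sigma_v\). Pair \(T\alpha+\Dc^*\beta=0\) with \(\chi^2T\alpha\), integrate by parts, and use \(\Dc\alpha=T\beta\). The result is
\[\int\chi^2\big(|T\psi|^2+|\alpha|^2|\beta|^2\big)\leq2\int\chi|d\chi||T\alpha||\beta| .\]
Take \(\chi=1\) on \(M'_v\), falling to zero over the next quarter of each neck. With \eqref{eq:KO} we obtain
\begin{equation}\label{eq:energy}
\int_{M_v'}|T\psi|^2+|\alpha|^2|\beta|^2\leq CL^{-3}.
\end{equation}

Elliptic estimates bound \(\nabla\psi\), so \(|\alpha||\beta|\to0\) uniformly on \(M'_v\). The fiber average of \(a\) has gradient controlled by \(|\alpha||\beta|\). By \eqref{eq:KO} and dominated convergence, its oscillation on \(M'_v\) tends to zero. By the definition of \(t\), the fiber average of \(b\) therefore tends to zero uniformly on each \(M_v'\). This has three consequences. We have \(\tau_e-t_v\to0\) for the legs of \(v\). The sum in \eqref{eq:crit2} tends to zero. By Stokes' theorem, \(\int_{M'_v}\eta_v\wedge db\to0\).

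Put \(s=\sup|\psi|\), which is attained on a core. We rule out three ranges for \(s\).

\emph{Step 2: \(s\) does not tend to zero.} The solutions converge on each \(\hat M_v\), and some limit has a nonzero spinor. By \eqref{eq:energy}, each limit has \(T\psi=0\) and \(\alpha\bar\beta=0\). So \(\alpha\) and \(\bar\beta\) are holomorphic, and one of them vanishes identically. By \eqref{eq:KO} and \eqref{eq:crit2},
\[\int_{\hat M_v}|\alpha|^2-|\beta|^2=\lim\mu_v=-2\partial_v\phi(t),\]
where \(t\) now denotes the limit. If \(t\in\Bc\), every limiting spinor vanishes, which is a contradiction.

Otherwise take \(v\) as in \eqref{eq:phi}, and suppose that \(t_v>0\). Then \(\beta\neq0\). So \(v\) is on a wall, \(t_v\geq R_v+\frac12\), and \(\sigma'_v(\tau_e)=\frac12\). Consider the bundle in which \(\bar\beta\) lives. By Step 1, the total integral of its Chern form tends to the value in \eqref{eq:degree}. By \eqref{eq:crit1}, each of the \(2k_0\) caps now contributes \(-\frac12\) in the limit. The integral over the base of \(\hat M_v\) is thus \(-d_v(t)-1+\frac12\deg v+k_0\), and the limiting holonomy around each leg is \(-1\).

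Since \(\beta\) is bounded, the limiting slope of the average of \(\log|\beta|\) is at most \(0\) on each neck and at most \(-\frac12\) on each leg. The argument principle gives \(d_v(t)\leq\frac12\deg v-1\). This contradicts \eqref{eq:outer} and the choice of \(R\). If \(t_v<0\), argue in the same way with \(\alpha\).

\emph{Step 3: \(sL\) is bounded.} Whenever \(s\to0\), \eqref{eq:KO} gives \(\int|\psi|^2\leq Cs\). So \(\nabla\phi\to0\), the limit of \(t\) lies in \(\Bc\), and \(t'-t\to0\). Eventually every \(\sigma_v'(\tau_e)\) is zero. Moreover, \eqref{eq:crit2} gives \(\mu_v=0\) for every \(v\) that is on a wall in the limit, because then \(|t_v|<R_v\).

If \(sL\) is bounded, then \((t',a-\theta_{t'},\psi/s)\) is a stretching sequence with \(\Lambda=L\) and \(\kappa=s^2L^2/2\). Its limit contradicts Proposition \ref{prop:tree}.

\emph{Step 4: \(s\to0\) and \(sL\to\infty\).} The same data form a stretching sequence with \(\Lambda=1/s\) and \(\kappa=\frac12\). Choose \(v\) with \(\psi_v\neq0\). It is live, so \(\mu_v=0\). Its open ends give solutions of \eqref{eq:ode} on \([0,\infty)\). After rescaling, the right side of \eqref{eq:energy} becomes \(C(sL)^{-3}\). So \(\alpha\beta=0\) along each of these solutions.

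By Lemmas \ref{lem:limit}(3) and \ref{lem:states}(c), one component of \(\psi_v\) vanishes, say \(\beta\). A nonzero solution of \eqref{eq:ode} never vanishes, so \(\beta=0\) along every open end.

For a neighbor \(u\), the form \(\theta_v\) annihilates the fibers of \(M_u\). So the integrand of \(\mu_v\) is bounded on \(M'_u\) by \(C|\alpha||\beta|\), in the splitting belonging to \(u\). By \eqref{eq:energy} and the Cauchy--Schwarz inequality, \(\mu_v=\int_{M'_v}J_1+O(1/L)\). Using \eqref{eq:KO} to control the tails, we conclude that
\[0=\mu_v/s\longrightarrow\sum_{e\text{ open}}\int_0^\infty|\alpha|^2\,dr .\]
The legs are open, so the right side is positive by Lemma \ref{lem:states}(b). This is the final contradiction.
\end{proof}

\section{Making the Kernels Simple}\label{sec:simple}

Regularity determines the sphere that lies over each cube. It does not show that these spheres are glued by the standard inclusions, since the negative eigenspaces could be twisted over the sets \(S_k\). Simplicity rules this out, and we now arrange it. This is where we use that the marked points lie on the real line.

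\subsection{Probes}
Let \(\rho\geq0\) be a smooth even function with \(\rho(0)=1\) that is positive exactly on \((-\frac38,\frac38)\). Let \(\chi\geq0\) be a bump function on \((-1,0)\) with integral one. At a vertex \(v\), label the top end by \(0\) and the end toward a child \(c\) by \(c\). On these ends define the \emph{probes}
\[\Xi_e\psi=\sum_{m,h}\rho(m)\int\chi(r)\Big(\rho(h-\tfrac14)\,\alpha_{m,h}(r)\pm i\rho(h+\tfrac14)\,\beta_{m,h}(r)\Big)dr,\]
with the plus sign at the top and the minus sign at the children. Let \(\Xi_e^*\) be the spinor that represents \(\Xi_e\).

Let \(W\geq0\) be a small nonzero bump function on the base of the core, supported in \(\im z>0\) and away from the ends. It acts on spinors by \((\alpha,\beta)\mapsto(W\alpha,-W\beta)\). For numbers \(f_c\in\C\), we study bounded solutions on \(\hat M_v\) of
\begin{equation}\label{eq:forced}
(D_t+W)\psi+\sum_cf_c\,\Xi_c^*=0 .
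\end{equation}
On the end \(c\), this adds \(-if_c\chi\rho(m)\rho(h+\frac14)\) to \(\alpha'\) and \(f_c\chi\rho(m)\rho(h-\frac14)\) to \(\beta'\) in \eqref{eq:mode}. It follows that the flux \(\Phi_c(r)\) on that end satisfies
\begin{equation}\label{eq:jump}
\Phi_c(0)-\Phi_c(-1)=\im(\bar f_c\,\Xi_c\psi).
\end{equation}

\begin{lemma}\label{lem:virial}
Let \(v\) be on a wall. Let \(\psi\) be a bounded solution of \eqref{eq:forced} with \(\Xi_0\psi=0\) and with zero flux on the legs and at the top. Then \(\sum_cp_c\Phi_c(-1)\geq0\). If equality holds, then \(\psi\) vanishes inside the tori \(r=-1\), and \(f_c=0\) for each \(c\) with \(\Phi_c(0)=0\).
\end{lemma}

\begin{proof}
Inside the tori \(r=-1\), equation \eqref{eq:dbar} holds with \(m+W\) in place of \(m\). The modes with \(m\neq0\) are not forced, and they vanish as before. We drop \(m\) from the notation. Apply Stokes' theorem to \(z\alpha\bar\beta\), take imaginary parts, and use \eqref{eq:ends}. This gives
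\[\int\im(z)\,W|\psi|^2=\sum_cp_c\Phi_c(-1)+\sum_{e\neq0}c'_e\im\sum_h\alpha_{h-1}\bar\beta_h+c'_0\im\sum_h\alpha_h\bar\beta_{h-1}.\]
Here \(c_e'>0\), and the coefficients are taken at \(r=-1\) on the end in question. We claim that the terms with a factor \(c'_e\) are nonpositive. On an end with no forcing, boundedness gives \(\alpha_h=0\) for \(h<0\) and \(\beta_h=0\) for \(h>0\). So the legs at finite points contribute nothing.

Suppose that the end is not critical. Let \(h\) be its eigenvalue in \((0,1)\), and put \(\lambda=\rho(h-\frac14)\) and \(\lambda'=\rho(h-\frac34)\). At least one of these is positive. Only the term with this \(h\) can be nonzero. At a child, the growing coefficients vanish at \(r=0\). Integrating back to \(r=-1\) gives
\begin{equation}\label{eq:dipole}
\beta_h=-c_1\lambda f_c,\qquad\alpha_{h-1}=ic_2\lambda'f_c,
\end{equation}
with \(c_1,c_2>0\). So \(\im\alpha_{h-1}\bar\beta_h\leq0\). At the top, \(\Xi_0\psi=0\) says that \(c_1\lambda\alpha_h+ic_2\lambda'\beta_{h-1}=0\) for some \(c_1,c_2>0\). So \(\im\alpha_h\bar\beta_{h-1}\leq0\).

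Suppose that the end is critical. Then the probe involves only \(h=0\), and at a child every term vanishes. At the top we have \(\alpha_0=-i\beta_0\), so the flux is \(-|\beta_0|^2\). Hence \(\alpha_0=\beta_0=0\), and again every term vanishes.

This proves the inequality. If equality holds, then \(\psi=0\) where \(W>0\). So \(\alpha\) and \(\bar\beta\) are holomorphic inside the tori \(r=-1\), and they vanish there. On a noncritical end, \eqref{eq:dipole} then gives \(f_c=0\). On a critical end, \(\Phi_c(0)=-\rho(\frac14)^2|f_c|^2\).
\end{proof}

\subsection{Between the Walls}
When \(v\) is far from a wall, its core no longer connects its children, and we must couple them directly. Consider matrices \(H=(H_{ec})\), where \(c\) is a child and \(e\) is either \(0\) or a child, such that the square block \((H_{c'c})\) is Hermitian. Let \(\Uc\) be the open set of those with
\[\sum_cp_c\im\big(\bar f_c(Hf)_c\big)<0\quad\text{whenever \(f\neq0\) and \((Hf)_0=0\).}\]
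Testing on basis vectors shows that every \(H_{0c}\) is nonzero. For a fixed row \((H_{0c})\) with nonzero entries, the condition is convex. It is satisfied by the Calogero--Moser matrix \cite{Mos} with zero diagonal and \(H_{cc'}=i\bar H_{0c}H_{0c'}/(p_c-p_{c'})\). Indeed, for this matrix the sum equals \(\frac12|(Hf)_0|^2-\frac12\sum|H_{0c}f_c|^2\). Hence \(\Uc\) is nonempty and connected.

\begin{lemma}\label{lem:green}
Let \(W\) be small enough. If \(t\in\Bc\) and \(v\) is not on a wall, then \(D_t+W\) is invertible on \(L^2(\hat M_v)\). Put \(\Gc_{ec}(t)=-\Xi_e(D_t+W)^{-1}\Xi_c^*\). There is a smooth family \(H^v(t)\) on \(\Bc\), vanishing near the walls of \(v\), such that \(\Gc+H^v\in\Uc\) off those walls.
\end{lemma}

\begin{proof}
Off the walls no end is critical, so the operator is Fredholm. Suppose that it has kernel for a sequence \(W\to0\). Normalized kernel elements converge to a nonzero state, so \(t_v\) approaches a wall, and we may assume that it does so from one side. The low mode decays on each end, so it has \(J_3=-nm/\sqrt{m^2+h^2}\), with \(h=0\) on the legs. This contradicts Lemma \ref{lem:states}(e).

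Now fix \(W\). We claim that \(\Gc\in\Uc\) near the walls. If not, there are decaying solutions of \eqref{eq:forced} with \(t_v\) approaching a wall, \(\sup|\psi|=1\), \(\Xi_0\psi=0\), and \(\sum p_c\im(\bar f_c\Xi_c\psi)\geq0\). Their flux at \(r=0\) vanishes on every end. The equation bounds \(f\), and the maximum of \(|\psi|\) is attained on the core. So they converge to a nonzero bounded solution. By \eqref{eq:jump} it has \(\sum p_c\Phi_c(-1)\leq0\). Lemma \ref{lem:virial} then shows that it is zero, a contradiction.

The coordinates other than \(t_v\) range over a box, and \(\Uc\) is open and connected. So the restriction of \(\Gc\) to a small neighborhood of the walls extends to a smooth map from the whole complement of the walls to \(\Uc\). Define \(H^v\) by subtracting \(\Gc\) from this extension.
\end{proof}

\subsection{The Perturbation}
Write \(\Xi_{v,e}\) for the probes at \(v\). Working up from the leaves, define functionals
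\[y_v=\Xi_{v,0}+(H^vf)_0,\qquad f_c=\delta\,\omega_c\,y_c .\]
Here \(\delta>0\) is small, and \(\omega_c\) is a smooth function of \((t_v,t_c)\) with values in the unit circle, chosen as follows.

Suppose that \(v\) and its child \(c\) are both on walls. Let \(A(r)=(\alpha_{0,0}-i\beta_{0,0})/\sqrt2\) along the neck between them, viewed from \(v\). This is the component of the critical mode in one eigenline of Clifford multiplication by \(dr\). The probe \(\Xi_{c,0}\) uses the opposite sign and the opposite direction of \(r\), so it reads the same component. Put \(\varrho=\sqrt2\rho(\frac14)\). Then \(\Xi_{v,c}=\varrho\int\chi A\) and \(\Xi_{c,0}=u\varrho\int\chi A\), taken over the two probe regions, with \(|u|=1\). We require \(\omega_cu=-i\) at these finitely many values of \((t_v,t_c)\).

Let \(P_t\) be the core perturbation whose quadratic form is
\begin{equation}\label{eq:P}
\sum_v\Big(\ip{W\psi,\psi}_{M_v}+\sum_{c}2\re(\bar f_c\,\Xi_{v,c})+\sum_c\bar f_c(H^vf)_c\Big).
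\end{equation}
The inner sums run over the children of \(v\), and each functional is evaluated on \(\psi\). By choosing first \(W\), then \(H^v\), and then \(\delta\), we make \(\|P_t\|\leq\delta_0\).

\begin{proposition}\label{prop:simple}
For large \(L\), the family \(D_t+P_t\) is simple, with functional \(y_{\mathrm{root}}\).
\end{proposition}

\begin{proof}
If not, there is a stretching sequence of kernel elements with \(b=0\), \(\Lambda=L\), and \(y_{\mathrm{root}}=0\). We show that every \(\psi_v\) vanishes, contrary to Lemma \ref{lem:limit}(1).

Differentiating \eqref{eq:P} shows that \(\psi_v\) satisfies \eqref{eq:forced} with one more term \(g_v\Xi_{v,0}^*\). Here \(g_{\mathrm{root}}=0\), and for a child \(c\) of \(v\),
\[g_c=\delta\bar\omega_c\big(\Xi_{v,c}+(H^vf)_c+\bar H^v_{0c}\,g_v\big).\]
We work down from the root. Assuming that \(y_v=g_v=0\), we show that \(\psi_v=0\) and that every \(f_c=0\). Then \(y_c=g_c=0\) for each child, and the induction continues.

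The terms of \eqref{eq:P} that belong to the subtree of \(c\) are unchanged when \(\psi\) is multiplied by a constant phase on that subtree. So their flux jumps cancel, and the flux leaving the subtree is \(\im(\bar g_cy_c)\). Together with \eqref{eq:jump} and \(g_v=0\), this gives
\begin{equation}\label{eq:fluxes}
\Phi_c(0)=\im\big(\bar f_c(\Xi_{v,c}+(H^vf)_c)\big),\qquad\Phi_c(-1)=\im\big(\bar f_c(H^vf)_c\big).
\end{equation}

Suppose that \(v\) is not on a wall in the limit. Then \(\psi_v\) decays, so \(\Phi_c(0)=0\) and \(\Xi_{v,e}=(\Gc f)_e\). With \(H=\Gc+H^v\in\Uc\), we have \(\im(\bar f_c(Hf)_c)=0\) for all \(c\) and \((Hf)_0=y_v=0\). So \(f=0\), and then \(\psi_v=0\).

Suppose that \(v\) is on a wall. Then \(H^v=0\), so \(\Xi_{v,0}=0\) and every \(\Phi_c(-1)=0\). The flux on a leg vanishes because the leg is capped. The flux at the top then vanishes by conservation. By Lemma \ref{lem:virial}, \(\psi_v\) vanishes inside the tori \(r=-1\). If the neck to \(c\) is closed, then \(\Phi_c(0)=0\) by Lemma \ref{lem:limit}(3), and so \(f_c=0\).

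If the neck to \(c\) is open, we follow the critical mode from \(v\) to \(c\). It starts at zero. Across the first probe, \(A\) rises to \(A_1=-i\varrho f_c\) while the other component stays zero, and \(\Xi_{v,c}=\varrho A_1/2\). Along the neck, \eqref{eq:ode} holds with \(\kappa=0\). So \(A\) arrives at the second probe with the value \(\gamma A_1\), where \(\gamma=\cosh(\ell_c\sqrt{m^2+h^2})\). Across that probe, \(A'=-i\bar u\varrho g_c\chi=\frac12\delta\varrho^2A_1\chi\). Since \(c\) is on a wall, \(y_c=\Xi_{c,0}\). Therefore
\[A_1=-i\varrho\,\delta\omega_c\,\Xi_{c,0}=-\delta\varrho^2\big(\gamma+\tfrac14\delta\varrho^2\big)A_1 .\]
The factor on the right is negative, so \(A_1=0\) and \(f_c=0\). With all the forcing terms zero, \(\psi_v\) vanishes on the ends as well.
\end{proof}

\section{The Equivalence}\label{sec:proof}

\subsection{Computing the Conley Index}

\begin{proof}[Proof of Theorem \ref{thm:main}]
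Fix \(L\) large enough for Propositions \ref{prop:regular}, \ref{prop:noirred}, and \ref{prop:simple}. To work in \(V\), replace each \(\theta_v\) by its coclosed part. This conjugates \(D_t\) by a family of gauge transformations, and we conjugate \(P_t\) and \(y_{\mathrm{root}}\) in the same way. Regularity and simplicity are unaffected. By Proposition \ref{prop:noirred}, the critical set of \(f\) is a copy of \(\Bc\), on which \(f=0\). By Theorem \ref{thm:swf}, \(\SWF(Y,\tf)\) is a suspension of \(\mathcal I(f,\Bc)\) by a rational multiple of \(\C\).

\emph{Step 1: decoupling \(b\).} Near \(\Bc\) the terms \(\sigma_v\) vanish, so
\[f=\phi_0(t)+\CS(b)+\tfrac12\ip{D_{\theta_t+b}\psi,\psi}.\]
Let \(\pi_v\colon\R\to[-R_v,R_v]\) be smooth and onto, with positive derivative on \((-R_v,R_v)\) and zero derivative elsewhere. Put \(\pi=\prod\pi_v\). We deform the operator in the last term of \(f\) by three linear homotopies:
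\[D_{\theta_t+b}\ \leadsto\ D_t\ \leadsto\ D_{\pi(t)}\ \leadsto\ D_{\pi(t)}+P_{\pi(t)} .\]
Throughout, the nearby critical points with \(\psi=0\) are exactly the points of \(\Bc\). Suppose that critical points with \(\psi\neq0\) accumulate at \(\Bc\). Then \(\psi/\|\psi\|_{L^2}\) converges to a kernel element of one of our regular families. Differentiating the functional in \(t\) shows that this element has \(\mu_v=0\) whenever \(|t_v|<R_v\). This contradicts \eqref{eq:nonchar}. So \(\Bc\) stays uniformly isolated, and its index is unchanged.

\emph{Step 2: passing to finite dimensions.} Let \(A_t\) be the compression of \(D_t+P_t\) to the spinor part \(\mathbb E\) of \(V^\lambda\). As \(\lambda\to\infty\), unit kernel elements of \(A_t\) subconverge to kernel elements of \(D_t+P_t\). So for large \(\lambda\), the family \(A_t\) is regular and simple and has the same spectral flow. By Proposition \ref{prop:regular}, it satisfies the hypotheses of Proposition \ref{prop:recognize}.

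The one-form part of \(V^\lambda\) is the \(\CS\)-orthogonal sum of \(\{t=0\}\) and the span of the projections of the \(\theta_v\). With respect to this splitting \(\CS=q_\lambda(t)+\CS(b)\), where \(q_\lambda\to q\). The restricted functional is therefore the sum of \(q_\lambda-q\) and
\[\phi_0(t)+\CS(b)+\tfrac12\ip{A_{\pi(t)}\psi,\psi}.\]
By the compactness in Section \ref{sub:swf}, a fixed small neighborhood of \(\Bc\) remains isolating while we remove the term \(q_\lambda-q\). By \eqref{eq:nonchar}, the critical set in that neighborhood is then \(\Bc\). Its index does not depend on the metric, so we use a product metric.

Since \(q_\lambda\) is positive definite, \(\CS(b)\) is nondegenerate and has as many negative directions as \(*d\) has on \(V^\lambda\). The variable \(b\) thus contributes a sphere that exactly cancels the real desuspension.

\emph{Step 3: an isolating block.} Put \(\Theta(t,\psi)=\ip{A_{\pi(t)}\psi,\psi}\). It remains to find the index of \(\Bc\) for the downward gradient flow of \(\phi_0+\frac12\Theta\). By the choice of \(\pi\), we have \(\nabla\phi_0\cdot\nabla_t\Theta=0\). Along the flow, with time \(s\),
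\[\tfrac d{ds}|\psi|^2=-2\Theta,\qquad\tfrac d{ds}\Theta=-2|A_{\pi(t)}\psi|^2-\tfrac12|\nabla_t\Theta|^2 .\]
By \eqref{eq:nonchar}, the last expression is negative when \(\psi\neq0\).

Let \(\Bc^+\) be a slightly larger box. For small \(\varepsilon\), the flow enters \(\Bc^+\times\{|\psi|\leq\varepsilon\}\) along the faces of \(\Bc^+\). So this set is an isolating block, and its exit set is \(\{|\psi|=\varepsilon,\ \Theta\leq0\}\). Zero is a regular value of \(\Theta\) on \(\{|\psi|=\varepsilon\}\), so the exit set is equivalent to \(Z_A(\Bc)\). The block is equivariantly contractible, so the index is \(\tilde\Sigma Z_A(\Bc)\). Proposition \ref{prop:recognize} now gives
\[\SWF(Y,\tf)\simeq\Sigma^{x\C}\Hc(G,\tf)\qquad\text{for some }x\in\Q .\]

\emph{Step 4: the absolute grading.} Let \(\delta\) denote the Fr\o yshov invariant of an \(S^1\)-spectrum, taken over \(\Z/2\) and normalized by \(\delta(S^{k\C})=k\). There are equivariant maps in both directions between \(Z_{w+\kk}(\Bc)\) and \(S(\C^{\max w+\kk})\). So \(\delta(\Hc(G,\tf))=\max w\).

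On the other hand, \(\delta(\SWF(Y,\tf))=\frac12d(Y,\tf)\). This follows from \cite{LM} and the absolutely graded isomorphism between monopole and Heegaard Floer homology \cite{KLT,CGH,Tau,CG,HR,Ram}. Finally, \(d(Y,\tf)=\max_K(K^2+|G|)/4=2\max w\) for every negative definite tree \cite{Zem,Kha}. Hence \(x=0\).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:split}]
Replace each \(S_k\) by \(S_k\cap\Bc\), and let \(k\) start at \(\min_{\Bc}w\). The lattice spectrum is the union of the pieces \((S_k)_+\wedge S^{k\C}\), and consecutive pieces meet in \((S_{k+1})_+\wedge S^{k\C}\). So it is the cofiber of
\[\bigvee_k(S_{k+1})_+\wedge S^{k\C}\longrightarrow\bigvee_k(S_k)_+\wedge S^{k\C}.\]
This map is the difference of the maps induced by \(S_{k+1}\subseteq S_k\) and by \(S^{k\C}\subseteq S^{(k+1)\C}\). The second is nonequivariantly null-homotopic, and the splitting follows.
\end{proof}

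\begin{proof}[Proof of Corollary \ref{cor:knot}]
The surgery formula of \cite{NC2} recovers the filtered lattice spaces of the surgered manifold from the knot lattice spaces and their flip maps. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Comparisons to Other Work}
Dai, Sasahira, and Stoffregen \cite{DSS} build their equivalence from Bauer--Furuta maps at the vertices of a path and adjunction homotopies along its edges. They check it using a surgery exact sequence. For a general tree, that method would require coherent homotopies over cubes of all dimensions. In our proof a single family of operators over \(\Bc\) supplies the coherence, and Section \ref{sec:simple} shows that it agrees with the standard one.

Several ingredients have earlier sources. The splitting of the Dirac operator on a circle bundle and the identity behind \eqref{eq:energy} come from the study of Seifert spaces by Mrowka, Ozsv\'ath, and Yu \cite{MOY} and by Nicolaescu \cite{Nic}. Holonomy perturbations that imitate surgery go back to Floer, and they were used for monopoles in \cite{CMW}. In the absence of irreducibles, Floer groups have been read off from Dirac operators over the torus of flat connections \cite{KM,LL}; here \(b_1=0\), and the perturbation creates the family of reducibles. The study of a family of quadratic forms through its index function is due to Agrachev; see \cite{AL}.

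\begin{thebibliography}{99}
\bibitem{AL} A. Agrachev and A. Lerario, \emph{Systems of quadratic inequalities}, Proc. Lond. Math. Soc. 105 (2012).
\bibitem{AB} B. Ammann and C. B\"ar, \emph{The Dirac operator on nilmanifolds and collapsing circle bundles}, Ann. Global Anal. Geom. 16 (1998).
\bibitem{BLZ} M. Borodzik, B. Liu, and I. Zemke, \emph{Lattice homology, formality, and plumbed L-space links}, arXiv:2210.15792.
\bibitem{CLM} S. Cappell, R. Lee, and E. Miller, \emph{Self-adjoint elliptic operators and manifold decompositions, Part II: Spectral flow and Maslov index}, Comm. Pure Appl. Math. 49 (1996).
\bibitem{CMW} A. Carey, M. Marcolli, and B.-L. Wang, \emph{The geometric triangle for 3-dimensional Seiberg--Witten monopoles}, arXiv:math/9907065.
\bibitem{CGH} V. Colin, P. Ghiggini, and K. Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology I--III}, arXiv:1208.1074, 1208.1077, 1208.1526.
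\bibitem{CG} D. Cristofaro-Gardiner, \emph{The absolute gradings on embedded contact homology and Seiberg--Witten Floer cohomology}, Algebr. Geom. Topol. 13 (2013).
\bibitem{DSS} I. Dai, H. Sasahira, and M. Stoffregen, \emph{Lattice homology and Seiberg--Witten Floer spectra}, arXiv:2309.01253.
\bibitem{GIP} K. G\c{e}ba, M. Izydorek, and A. Pruszko, \emph{The Conley index in Hilbert spaces and its applications}, Studia Math. 134 (1999).
\bibitem{HR} Y. Huang and V. Ramos, \emph{An absolute grading on Heegaard Floer homology by homotopy classes of oriented 2-plane fields}, J. Symplectic Geom. 15 (2017).
\bibitem{Kha} I. Khan, \emph{The Heegaard Floer d-invariant for more rational homology spheres}, arXiv:2605.05332.
\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.
\bibitem{KLT} \c{C}. Kutluhan, Y.-J. Lee, and C. Taubes, \emph{HF=HM I--V}, Geom. Topol. 24 (2020).
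\bibitem{LM} T. Lidman and C. Manolescu, \emph{The equivalence of two Seiberg--Witten Floer homologies}, Ast\'erisque 399 (2018).
\bibitem{LL} F. Lin and M. Lipnowski, \emph{Dirac spectral flow and Floer theory of hyperbolic three-manifolds}, arXiv:2506.07238.
\bibitem{Man} C. Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with \(b_1=0\)}, Geom. Topol. 7 (2003).
\bibitem{Mos} J. Moser, \emph{Three integrable Hamiltonian systems connected with isospectral deformations}, Adv. Math. 16 (1975).
\bibitem{MOY} T. Mrowka, P. Ozsv\'ath, and B. Yu, \emph{Seiberg--Witten monopoles on Seifert fibered spaces}, Comm. Anal. Geom. 5 (1997).
\bibitem{Nem} A. N\'emethi, \emph{Lattice cohomology of normal surface singularities}, Publ. Res. Inst. Math. Sci. 44 (2008).
\bibitem{Nic} L. Nicolaescu, \emph{Adiabatic limits of the Seiberg--Witten equations on Seifert manifolds}, arXiv:dg-ga/9601007.
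\bibitem{NC1} S. Niemi-Colvin, \emph{Invariance and naturality of knot lattice homology and homotopy}, arXiv:2202.08941.
\bibitem{NC2} S. Niemi-Colvin, \emph{An iterable surgery formula on involutive knot lattice homotopy}, arXiv:2407.15274.
\bibitem{OSS} P. Ozsv\'ath, A. Stipsicz, and Z. Szab\'o, \emph{Knots in lattice homology}, Comment. Math. Helv. 89 (2014).
\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Floer homology of plumbed three-manifolds}, Geom. Topol. 7 (2003).
\bibitem{Ram} V. Ramos, \emph{Absolute gradings on ECH and Heegaard Floer homology}, Quantum Topol. 9 (2018).
\bibitem{Tau} C. Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. 14 (2010).
\bibitem{Zem} I. Zemke, \emph{The equivalence of lattice and Heegaard Floer homology}, arXiv:2111.14962.
\end{thebibliography}

\end{document}
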